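# Strong unique continuation and sharp asymptotics at conical singularities of mean curvature flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compare two mean curvature flows near a singular point at which they have the same asymptotically conical tangent flow. No global graphical hypothesis is made. Either their rescaled difference decays at an eigenvalue rate $\lambda$, and the singular time slices have contact of order exactly $1-2\lambda$ along every end, or these slices coincide near the singular point. Consequently, at its first singular time, a closed embedded flow in $\mathbb R^3$ never converges super-exponentially to an asymptotically conical shrinker. Also, a closed connected flow with only conical singularities is determined by its final slice to infinite order at one point. Examples on every asymptotically conical shrinker show that the local result is sharp.

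## 1. Introduction

### 1.1 Known results

A rescaled flow converging faster than every exponential to a *compact* shrinker is stationary, by Martin-Hagemayer and Sesum [MS]. Daniels-Holgate and Hershkovits [DH1] extended this to pairs of flows. Huang and Zhao [HZ] treated entire graphs over cylinders. For asymptotically conical (AC) shrinkers, the best results I know are the following.

* Song [So, Theorem 1.1] considers rescaled flows that are **entire** graphs of a function $w$, with $\sup_\tau\|w\|_{C^1}$ small and $\int\|w\|_{C^0}\,d\tau<\infty$. The conclusion is that either $w\equiv0$ or $e^{-\lambda\tau}w$ converges to a nonzero eigenfunction. These hypotheses exclude closed flows. The same paper constructs a super-exponentially decaying local graph over one immersed shrinker, on domains of radius comparable to $\tau$.
* Daniels-Holgate and Hershkovits [DH2] consider two closed flows with only AC singularities at the first singular time $0$. The flows coincide if their **entire** final slices agree. They also coincide if their **global** Hausdorff distance is $o(\exp(-|t|^{-\beta}))$ for some $\beta>0$.
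* Chen, Lee, Sun and Zhao [CLSZ] construct closed flows with a prescribed leading eigenfunction, for eigenvalues in $(-\frac12,0)$.

### 1.2 Setting

Let $n\ge2$ and let $\Sigma^n\subset\mathbb R^{n+1}$ be a properly embedded AC shrinker; it is necessarily connected. Hyperplanes are allowed. Let $\mathcal C$ be its asymptotic cone without the vertex, and $\Gamma$ the smooth embedded link. Write $\mathbf\Sigma$ for the flow $\Sigma_t=\sqrt{-t}\,\Sigma$, with $\Sigma_0=\mathcal C$. Put
$$\varrho=(|x|^2-t)^{1/2},\qquad \langle y\rangle=(1+|y|^2)^{1/2},\qquad L=\Delta-\tfrac12\langle y,\nabla\cdot\rangle+|A|^2+\tfrac12 .$$
Eigenfunctions satisfy $L\varphi=\lambda\varphi$. The norms $\|\cdot\|$ and $\|\cdot\|_1$ are those of $L^2$ and $W^{1,2}$ with weight $e^{-|y|^2/4}$.

A smooth properly embedded mean curvature flow $M$ in $\{t\le0,\ 0<\varrho<r_0\}$ is **modelled on $\Sigma$** if, as $r\to0$, the flows $r^{-1}M_{r^2t}$ converge to $\mathbf\Sigma$ smoothly, with multiplicity one, on compact subsets of $\{t\le0\}\setminus\{(0,0)\}$.

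The rescaled flow $\tilde M_\tau=e^{\tau/2}M_{-e^{-\tau}}$ has normal speed $\phi=\frac12\langle y,\nu\rangle-H$. We say that $M$ has **finite length** if
$$\int^\infty\|\phi\|_{L^2(\tilde M_\tau\cap B_R)}\,d\tau<\infty\qquad\text{for every }R.$$
This is trivial for $\mathbf\Sigma$. By Chodosh and Schulze, both properties hold at every multiplicity-one AC singularity of a closed flow; see (F1) below.

Let $M,M'$ be modelled on $\Sigma$. After decreasing $r_0$, they are normal graphs of functions $U,U'$ over $\mathbf\Sigma$ on a neighbourhood of $\{0<\varrho\le r_0\}$. Set
$$h=U'-U,\qquad w(y,\tau)=e^{\tau/2}h(e^{-\tau/2}y,-e^{-\tau}).$$
Norms of $w(\tau)$ are taken over $\{\langle y\rangle\le r_0e^{\tau/2}\}$. If $M=\mathbf\Sigma$, then $w$ is the usual graph function of the rescaled flow of $M'$.

### 1.3 New results

**Theorem A (asymptotics).** *Let $M,M'$ be modelled on $\Sigma$.*

1. *The limit $\lambda=\lambda(M,M')=\lim_{\tau\to\infty}\tau^{-1}\log\|w(\tau)\|$ exists. It is $-\infty$ or a nonpositive eigenvalue of $L$.*
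2. *Suppose $\lambda>-\infty$, and put $d=1-2\lambda$. Every sequence $\tau_i\to\infty$ has a subsequence along which $w/\|w\|$ converges to a unit $\lambda$-eigenfunction. For every component $\Gamma_0$ of $\Gamma$,*
$$\max_{\omega\in\Gamma_0}|h(r\omega,0)|\asymp r\,\|w(-2\log r)\|=r^{d+o(1)}\qquad(r\to0).$$
3. *If $-\infty<\lambda<0$ and $\lambda(\mathbf\Sigma,M)<0$ (for example, $M=\mathbf\Sigma$), then $e^{-\lambda\tau}w$ converges to a nonzero $\lambda$-eigenfunction.*
4. *If $\lambda=0$ and $M=\mathbf\Sigma$, then $\|w(\tau)\|\ge c/\tau$ for large $\tau$.*

*The convergence in 2 and 3 holds in $C^\infty_{\rm loc}$ and in every Gaussian $W^{m,2}$ norm.*

**Theorem B (strong unique continuation).** *Suppose also that $M$ has finite length. The following are equivalent.*

* (a) *For some nonempty bounded open $\Omega\subset\Sigma$, $\|w(\tau)\|_{L^2(\Omega)}=O(e^{-j\tau})$ for all $j$.*
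* (b) *For some component $\Gamma_0$ of $\Gamma$, $\max_{\omega\in\Gamma_0}|h(r\omega,0)|=O(r^j)$ for all $j$.*
* (c) *$\lambda(M,M')=-\infty$.*
* (d) *$M_0=M_0'$ near the origin.*
* (e) *$|h|\le Ce^{-c/|t|}$ in a fixed neighbourhood of $(0,0)$, for some $c>0$.*

For a closed embedded flow with first singular time $0$, consider the following condition.

> **(H)** At $\mathcal H^{n-1}$-almost every singular point $(p,0)$, some tangent flow is a multiplicity-one round cylinder.

We check in §5 that (H) holds if all tangent flows at time $0$ are smooth, embedded and of multiplicity one. In particular, **(H) always holds when $n=2$.**

**Theorem C (global rigidity).**

1. *There is $\varepsilon=\varepsilon(\Sigma)>0$ with the following property. Let the graph of $w:\Sigma\times[0,\infty)\to\mathbb R$ be a smooth rescaled flow with $|w|\le\varepsilon\langle y\rangle$ and $|\nabla w|\le\varepsilon$, and suppose $w\to0$ locally uniformly. Then either $w\equiv0$, or Theorem A applies with $M=\mathbf\Sigma$ and $\lambda>-\infty$, and $\sup_\Sigma|w(\tau)|\ge ce^{\tau/2}$ for large $\tau$.*
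2. *Let $M'$ be a closed embedded flow with first singular time $0$ that satisfies (H) and is modelled on $\Sigma$ at $(0,0)$. Then $\lambda(\mathbf\Sigma,M')>-\infty$. Hence either $\|w\|\ge c/\tau$, or $e^{-\lambda\tau}w$ converges to a nonzero eigenfunction.*
3. *Let $M,M'$ be closed connected embedded smooth flows on $[-T,0)$, all of whose singularities at time $0$ are AC of multiplicity one. Suppose both are modelled on $\Sigma$ at $(0,0)$ and one of (a)–(e) holds there. Then $M_t=M'_t$ for all $t$.*

**Theorem D (sharpness).** *For every $\Sigma$ there is a flow $M'$ modelled on $\Sigma$, with $\lambda(\mathbf\Sigma,M')=-\infty$, that differs from $\mathbf\Sigma$ in every neighbourhood of $(0,0)$.*

Theorems A, B and C(2) remove the entire-graph, smallness and integrability hypotheses of [So, Theorem 1.1], and they cover singularities of closed flows. Theorem C(1) shows that **the hypotheses of that theorem already force $w\equiv0$**, so its second alternative never occurs. Theorem C(3) replaces the global hypotheses of [DH2] by infinite-order agreement at one point. Theorem D gives embedded local counterexamples for every $\Sigma$, on rescaled domains of radius comparable to $e^{\tau/2}$.

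I do not know whether (H) can be removed from C(2) when $n\ge3$. No other result here uses it.

The main tool is the Carleman inequality of §4. It follows the scheme of [EF, EFV] for linear parabolic equations. The idea of convexifying the weight in space and time according to a summable modulus is due to Koch and Tataru [KT]. Here the background flow is singular, and the modulus measures its failure to be self-similar.

## 2. Preliminaries

### 2.1 Quoted results

**(F1)** [CS, Theorem 1.1, Corollary 1.2, §9]. A flow with bounded area ratios that has $\mathbf\Sigma$ as a multiplicity-one tangent flow at $(0,0)$ is modelled on $\Sigma$. The convergence up to $t=0$ comes from pseudolocality. The flow also has finite length: the Łojasiewicz–Simon argument there shows that the Gaussian $L^2$ norm of $\phi$ is integrable in time. Our proofs use this last assertion only for C(3).

**(F2)** [CS, §3]. The operator $L$ is self-adjoint and bounded above, with compact resolvent and form domain $W^{1,2}$. Ecker's inequality $\|\,|y|\zeta\|\le C\|\zeta\|_1$ holds.

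**(F3)** [Be, Theorem 1.2]. Let $\varphi\ne0$ be an eigenfunction with eigenvalue $\lambda\le0$, and let $d=1-2\lambda$. On each end $\mathcal E$ of $\Sigma$, the quantity $R^{1-n-2d}\int_{\mathcal E\cap\partial B_R}\varphi^2$ has a positive limit as $R\to\infty$. Indeed, by the cited theorem a zero limit makes $\varphi$ vanish far out on $\mathcal E$, and hence on all of $\Sigma$.

**(F4)** [Wa]. Two shrinker ends asymptotic to the same regular cone agree outside a compact set.

**(F5)** [DH2]. Two closed embedded flows that are smooth up to time $0$ except at finitely many multiplicity-one AC singular points at that time, and that have the same time-$0$ slice, coincide.

**(F6)** [LR, FI, Mi]; see also [LL, §1.1]. Let $\mathcal O$ be a nonempty open subset of a closed connected Riemannian manifold. For $T\le1$, the heat equation can be steered from any $w_0\in L^2$ to $0$ in time $T$ by a source supported in $\mathcal O$, of $L^2$ norm at most $e^{C/T}\|w_0\|_{L^2}$.

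We also use the classical fact that time slices of smooth flows, including a final slice, are real analytic.

### 2.2 Graph equations

Our conventions are $A=D\nu$ and $\vec H=-H\nu$. Time derivatives on a flow follow the normal motion. Put
$$[u]_k=\sum_{j\le k}\varrho^{j-1}|\nabla^ju|.$$

Suppose that the normal graph of $u$ over a flow modelled on $\Sigma$ is again a mean curvature flow, and that $[u]_1$ is small. Let $\xi=(I+uA)^{-1}\nabla u$ and $\hat g=(I+uA)^2+du\otimes du$. Pairing the flow equation with the normal vector $\nu-\xi$ of the graph gives
$$\partial_tu=H+u\langle\xi,\nabla H\rangle+\hat g^{ij}\Big(\nabla_{ij}u-A_{ij}-uA^2_{ij}-\big\langle\xi,\,u_iAe_j+u_jAe_i+u(\nabla_iA)e_j\big\rangle\Big).$$
Thus
$$\partial_tu=\Delta u+|A|^2u+Q,\qquad |Q|\le C\varrho^{-1}[u]_2[u]_1. \tag{2.1}$$
More precisely,
$$Q=(\hat g^{ij}-g^{ij})\nabla_{ij}u+\varrho^{-1}B(\varrho A,\varrho^2\nabla A;\,u/\varrho,\nabla u),$$
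where $B$ is smooth and vanishes to second order in its last two arguments.

Call a linear equation
$$\mathcal Pu:=\partial_tu-\Delta u-|A|^2u-a_2\cdot\nabla^2u-a_1\cdot\nabla u-a_0u=0$$
**admissible** if $|a_2|\le\frac12$ and $|\nabla^j\partial_t^ia_l|\le C_{ij}\varrho^{\,l-2-j-2i}$ for all $i,j$. A modelled flow has bounded geometry at scale $\varrho$. So the usual interior parabolic estimates hold for admissible equations on backward cylinders of size at most $c\varrho$, uniformly and up to $t=0$.

For small $r_0$, the following three bounded functions solve admissible equations.

* The function $h$ on $\mathbf\Sigma$. Subtracting the equations for $U'$ and $U$ gives coefficients with
$$|a_2|+\varrho|\nabla a_2|+\varrho|a_1|+\varrho^2|a_0|\le C\delta,\qquad \delta:=[U]_2+[U']_2, \tag{2.2}$$
and $\delta\to0$ as $\varrho\to0$.
* The height $u$ of $M'$ as a normal graph over $M$. Moreover $|u(x+U\nu,t)|\asymp|h(x,t)|$, since both are comparable to the distance from $x+U\nu$ to $M'_t$.
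* The function $\sigma=\langle x,\nu\rangle+2tH$ on $M$. It satisfies $\partial_t\sigma=\Delta\sigma+|A|^2\sigma$ and $\sigma=2\sqrt{-t}\,\phi$.

### 2.3 The core controls the conical region

Barriers similar to those below are used in [CLSZ].

**Lemma 1.** *Let $u$ be a bounded solution of an admissible equation on $\{0<\varrho\le r_0\}$, and let $p>0$. There are $R,C,\ell_0$ such that, with $m(\ell)=\sup_{|x|\le R\ell}|u(x,-\ell^2)|$,*
$$\sup_{\varrho=r}|u|\le Cr^p+C\sup_{0<\ell\le\ell_0}m(\ell)\min\{r/\ell,\ell/r\}^p\qquad(r\le\ell_0).$$

*Proof.* Where $|x|^2\ge|t|$, we have $\big|\mathcal P|x|^b\big|\le C_b|x|^{b-2}$ for every real $b$. Take $K$ large, $R^2=2K$ and $\ell_0=r_0/(2R)$. On the region $\mathcal D=\{R\sqrt{-t}\le|x|\le r_0/2\}$, the functions
$$\beta_\pm=|x|^{\pm p}\big(1+Kt/|x|^2\big)$$
satisfy $\frac12|x|^{\pm p}\le\beta_\pm\le|x|^{\pm p}$ and $\mathcal P\beta_\pm\ge(K-C_p)|x|^{\pm p-2}\ge0$.

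Fix $r$, and let $S$ be the supremum on the right side of the lemma. Then $m(\ell)\le S\big((\ell/r)^p+(r/\ell)^p\big)$. Hence
$$|u|\le 2R^pS\,(r^{-p}\beta_++r^p\beta_-)+C\beta_+$$
on the parabolic boundary of $\mathcal D$. The maximum principle on the compact sets $\mathcal D\cap\{t\le-\epsilon\}$ gives this inequality in $\mathcal D$, and continuity extends it to $t=0$. Evaluate it where $\varrho=r$.

At the remaining points with $\varrho=r$, we have $|u|\le m(\sqrt{-t})$ and $r/(2R)\le\sqrt{-t}\le r$. ∎

## 3. Proof of Theorem A

Call a function of $\tau$ *negligible* if it is $O(e^{-j\tau})$ for all $j$. Let $v=\chi(e^{-\tau/4}|y|)\,w$, where $\chi$ is a cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Since $|w|+|\nabla w|\le C\langle y\rangle$, the norm $\|w-v\|$ is negligible. Dominated convergence gives $\|v\|\to0$.

Rescaling the equation for $h$ gives
$$\partial_\tau v=Lv+E,\qquad E=\tilde a_2\cdot\nabla^2v+\tilde a_1\cdot\nabla v+\tilde a_0v+E_0. \tag{3.1}$$
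Here $\mathfrak e(\tau):=\|E_0\|$ is negligible, and $|\tilde a_2|+|\nabla\tilde a_2|+|\tilde a_1|+|\tilde a_0|\le C\delta$ by (2.2). On the support of $v$ we have $\varrho\le Ce^{-\tau/4}$, so $\delta\to0$ uniformly there. Integrating the second-order term by parts and using Ecker's inequality, we get
$$|\langle E,\zeta\rangle|\le\big(o(1)\|v\|_1+\mathfrak e\big)\|\zeta\|_1 . \tag{3.2}$$
In particular, for large $\tau$,
$$\big|(\|v\|^2)'\big|\le C\|v\|_1^2+\mathfrak e^2,\qquad (\|v\|^2)'\le-\|v\|_1^2+C\|v\|^2+C\mathfrak e^2. \tag{3.3}$$

**Step 1: the rate.** We use a variant of the argument of Merle and Zaag [MZ]. Fix $\mu\notin\operatorname{spec}L$ and $\kappa>0$. Let $v_+$ and $v_-$ be the spectral projections of $v$ above and below $\mu$, and set $q=\|v_+\|^2-\kappa\|v_-\|^2$. By (3.2), for large $\tau$,
$$q'-2\mu q=2\langle(L-\mu)v+E,\ v_+-\kappa v_-\rangle\ge c\|v\|_1^2-C\mathfrak e^2 .$$
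Therefore $G=e^{-2\mu\tau}q-C\int_\tau^\infty e^{-2\mu s}\mathfrak e(s)^2ds$ satisfies $G'\ge ce^{-2\mu\tau}\|v\|_1^2$. There are two cases.

* $(+)$ $G$ is eventually positive. Then $\|v\|^2\ge q\ge ce^{2\mu\tau}$ for large $\tau$.
* $(-)$ $G\le0$ for all large $\tau$. Then $\max(q,0)$ is negligible and $\int^\infty e^{-2\mu\tau}\|v\|_1^2\,d\tau<\infty$. By (3.3), $e^{-2\mu\tau}\|v\|^2$ has integrable derivative, so $\|v\|\le Ce^{\mu\tau}$.

Thus no $\mu\notin\operatorname{spec}L$ lies strictly between the lower and upper limits of $\tau^{-1}\log\|v\|$. Hence $\lambda\in[-\infty,0]$ exists. For every $\kappa$, case $(+)$ holds if $\mu<\lambda$, and case $(-)$ holds if $\mu>\lambda$.

If $\lambda$ were finite and not an eigenvalue, values of $\mu$ just above and just below it would define the same $q$. Then $(+)$ and $(-)$ would contradict each other. This proves part 1.

Interior estimates give
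$$\sup_{B_R}|w(\tau)|\le C_R\sup_{[\tau-1,\tau]}\|v\|. \tag{3.4}$$
Together with Lemma 1 for $p=1-2\mu$, and interior estimates once more, this yields
$$[h]_2\le C_\mu\varrho^{-2\mu}\qquad\text{whenever }\lambda<\mu<0. \tag{3.5}$$

**Step 2: the dominant mode.** From now on let $\lambda>-\infty$, so that negligible terms are also negligible relative to $\|v\|$. Let $\Pi$ be the projection onto $\ker(L-\lambda)$.

Use $(+)$ with $\mu$ just below $\lambda$ and $\kappa$ arbitrarily large. Use $(-)$ with $\mu$ just above $\lambda$ and $\kappa$ arbitrarily small. Together these give
$$\|v-\Pi v\|=o(\|v\|). \tag{3.6}$$
By (3.3),
$$\sup_{[\tau,\tau+1]}\|v\|^2+\int_\tau^{\tau+1}\|v\|_1^2\le C\|v(\tau)\|^2.$$
Integrating $(\Pi v)'=\lambda\Pi v+\Pi E$ and using (3.2) and (3.6), we obtain
$$v(\tau+s)=e^{\lambda s}v(\tau)+o(\|v(\tau)\|)\quad\text{in }L^2. \tag{3.7}$$
This holds uniformly for $s\in[0,1]$, and hence for $s$ in any compact subset of $\mathbb R$.

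**Step 3: blow-up, including the final time.** Put $J(r)=r\|v(-2\log r)\|$ and $p=d+1$. By (3.7), $J(br)/J(r)\to b^d$ as $r\to0$, locally uniformly in $b>0$. Iterating, for small $\ell$ and $r$,
$$J(\ell)\le CJ(r)\max\{\ell/r,r/\ell\}^p,\qquad r^p\le CJ(r).$$
By (3.4) and (3.7), the function $m$ of Lemma 1 for $h$ satisfies $m(\ell)\le CJ(\ell)$ for small $\ell$. Lemma 1 and interior estimates now give
$$\varrho^{j+2i}|\nabla^j\partial_t^ih|\le C_{ij}J(\varrho) \tag{3.8}$$
for small $\varrho$. Consequently, for large $\tau$, on the whole domain of $w$,
$$|\nabla^jw(y,\tau)|\le C_j\|v(\tau)\|\langle y\rangle^p. \tag{3.9}$$

Let $\tau_i\to\infty$ and $r_i=e^{-\tau_i/2}$. By (3.6), along a subsequence $v(\tau_i)/\|v(\tau_i)\|$ converges in $L^2$ to a unit eigenfunction $\varphi$. By (3.9), $w(\tau_i)/\|w(\tau_i)\|$ converges to $\varphi$ in $C^\infty_{\rm loc}$ and in every $W^{m,2}$.

By (3.8), a further subsequence of $h(r_ix,r_i^2t)/J(r_i)$ converges smoothly on $\mathbf\Sigma$, up to $t=0$ away from the origin. By (3.7), the limit $\Phi$ satisfies
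$$\Phi(x,t)=(-t)^{d/2}\varphi(x/\sqrt{-t})\qquad(t<0).$$
Hence $\int_{\Gamma_0}\Phi(\cdot,0)^2$ is the limit in (F3), and it is positive. So every sequence $r_i\to0$ has a subsequence along which $\max_{\Gamma_0}|h(r_i\omega,0)|/J(r_i)$ has a positive finite limit. This proves part 2.

**Step 4: parts 3 and 4.** In part 3, apply (3.5) to both $h$ and $U$. It gives $\delta\le Ce^{-c\tau}$ on the support of $v$. Then (3.1), (3.6) and (3.9) give $\|E\|\le Ce^{-c\tau}\|\Pi v\|$. Thus $Y=e^{-\lambda\tau}\Pi v$ satisfies $\|Y'\|\le Ce^{-c\tau}\|Y\|$. As in [So], Gronwall's inequality shows that $Y$ has a nonzero limit. Now use (3.6) and (3.9).

In part 4, we have $\delta=[h]_2\le C\|v\|\langle y\rangle^{p+1}$. Hence $\|(\Pi v)'\|\le\|E\|\le C\|\Pi v\|^2$, and so $\|\Pi v\|^{-1}\le C\tau$. ∎

## 4. Proof of Theorem B

Throughout this section we work on $M$, which has finite length.

### 4.1 A Dini modulus of self-similarity

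**Lemma 2.** *For every $\varepsilon_0>0$ there are $r_1>0$ and a smooth $\eta:(0,\infty)\to(0,\varepsilon_0]$ such that*
$$\int_0^\infty\eta\,\frac{dr}r\le\varepsilon_0,\qquad |(r\partial_r)^i\eta|\le\frac{\eta}{10}\quad(i=1,2,3),$$
*and $[\sigma]_2+2|\sigma||A|\le\eta(\varrho)$ on $\{\varrho\le r_1\}$.*

*Proof.* Apply Lemma 1 to $\sigma$ with $p=2$. For large $j$, let $m_j$ be the supremum of $m(\ell)/\ell$ over $e^{-j-1}\le\ell\le e^{-j}$. The interior $L^1$–$L^\infty$ estimate gives
$$m_j\le C\int_{2j-1}^{2j+2}\|\phi\|_{L^2(\tilde M_\tau\cap B_{2R})}\,d\tau,$$
so $\sum m_j<\infty$.

The sequence $b_i=e^{-i}+\sum_jm_je^{-|i-j|}$ is summable, and its consecutive terms are comparable. By Lemma 1 and interior estimates, $[\sigma]_2+2|\sigma||A|\le Cb_i$ where $e^{-i-1}\le\varrho\le e^{-i}$. Take
$$\eta(r)=2C\sum_{i\ge i_0}b_i\operatorname{sech}\frac{i+\log r}{10},\qquad r_1=e^{-i_0},$$
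with $i_0$ large. ∎

In particular,
$$\eta(r)\le\eta(r')\max\{r/r',r'/r\}^{1/10}. \tag{4.1}$$

### 4.2 The Carleman inequality

Use backward time $s=-t$, and put $P=\partial_s+\Delta+|A|^2$. For $\alpha\ge1$ and a constant $\Lambda$, define
$$\theta(s)=\eta(\sqrt s)+\eta(\sqrt{\alpha s}),\qquad N(s)=\alpha\Big(2-\Lambda\int_0^s\theta(s')\frac{ds'}{s'}\Big).$$
If $4\Lambda\varepsilon_0\le1$, then $\alpha\le N\le2\alpha$ and $\Lambda\theta\le1$. Let $k(s)$ be any solution of $sk'=-2N$, and set
$$\Psi=\varrho^2\eta(\varrho),\qquad f=\frac{|x|^2}{4s}+\frac n2\log s-\frac\Psi s-k(s),\qquad d\gamma=e^{-f}d\mathcal H^n,\qquad d\mathfrak m=d\gamma\,\frac{ds}s .$$

**Proposition 3.** *There are $\Lambda$ and $\varepsilon_0\le\frac18$, with $4\Lambda\varepsilon_0\le1$, such that for all $\alpha\ge1$ and all smooth $u$ on $M$ with compact support in $\{s>0,\ \varrho<r_1\}$,*
$$\int\theta\,\big(\alpha u^2+s|\nabla u|^2\big)\,d\mathfrak m\le\int s^2|Pu|^2\,d\mathfrak m. \tag{4.2}$$

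*Proof.* Write $z=\varrho^2/s\ge1$, and write $\eta$ for $\eta(\varrho)$. Constants $C$ depend only on $n$ and on bounds for $\varrho^{j+1}|\nabla^jA|$, $j\le2$. They do not depend on $\alpha$, $\Lambda$ or the small number $\varepsilon_0$, as long as $4\Lambda\varepsilon_0\le1$.

**Step 1: the commutator.** Define
$$D=\partial_s+\nabla f\cdot\nabla,\qquad \Delta_f=\Delta-\nabla f\cdot\nabla,\qquad W=-\partial_sf+\Delta f-|\nabla f|^2+H^2.$$
Since $\partial_sg=2HA$, we have
$$\frac d{ds}\int\psi\,d\gamma=\int(D\psi+W\psi)\,d\gamma$$
for compactly supported $\psi$, and
$$2\langle\nabla Du,\nabla u\rangle=D|\nabla u|^2+2(HA+\nabla^2f)(\nabla u,\nabla u).$$
These identities and integration by parts give
$$\begin{aligned}
2\int(Du+\tfrac12Wu)(\Delta_fu-\tfrac12Wu)\,d\gamma={}&-\frac d{ds}\int\big(|\nabla u|^2+\tfrac12Wu^2\big)d\gamma\\
&+\int\Big(-2(HA+\nabla^2f)(\nabla u,\nabla u)-u\langle\nabla W,\nabla u\rangle+\tfrac12(DW)u^2\Big)d\gamma .
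\end{aligned}$$

Split $sP=\mathcal A+\mathcal S$, where
$$\mathcal A=s(D+\tfrac12W),\qquad \mathcal S=s(\Delta_f-\tfrac12W+|A|^2).$$
Multiply the last identity by $s$ and integrate in $s$. Adding the contribution of the potential $s|A|^2$, we obtain
$$2\int\mathcal Au\,\mathcal Su\,d\mathfrak m=\int s\Big(\mathcal T(\nabla u,\nabla u)-u\langle\nabla(sW),\nabla u\rangle+D\big(\tfrac12sW-s|A|^2\big)u^2\Big)d\mathfrak m, \tag{4.3}$$
where $\mathcal T=g-2s(HA+\nabla^2f)$.

**Step 2: the coefficients.** We have $\nabla^2|x|^2=2g-2\langle x,\nu\rangle A$ and $\langle x,\nu\rangle=\sigma+2sH$. Therefore
$$\mathcal T=\sigma A+2\nabla^2\Psi .$$
As a function of $\varrho$, $\Psi$ satisfies $\eta\le\Psi'/\varrho\le3\eta$ and $\Psi''\ge\eta$. Its Euclidean Hessian in $x$ is thus at least $\eta I$. The Hessian on $M$ has the additional term $-(\Psi'/\varrho)\langle x,\nu\rangle A$, and $|\langle x,\nu\rangle||A|\le\eta/2+C/z$. By (4.1), $\eta/z\le\eta(\sqrt s)\le\theta$. Since $|\sigma||A|\le\eta/2$, for small $\varepsilon_0$ we get
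$$\mathcal T\ge(\eta-C\theta)\,g. \tag{4.4}$$

Next, direct computation gives $sW=-2N+V$, where
$$V=\frac1s\Big(\frac{\sigma^2}4-\Psi+\langle x,\nabla\Psi\rangle-|\nabla\Psi|^2\Big)+\partial_s\Psi-\Delta\Psi .$$
The term $\sigma^2/(4s)$ is the one in Huisken's monotonicity formula. Use Lemma 2, the equation for $\sigma$, and $|\nabla f|\le C\varrho/s$. They give
$$|V|\le C\eta z,\qquad s|\nabla V|\le C\eta\varrho,\qquad s|DV|\le C\eta z. \tag{4.5}$$

Finally, $s\partial_s+\frac12x^T\cdot\nabla$ is minus the normal time derivative of the rescaled flow, and $s|A|^2$ is the squared curvature of that flow. The variation formula for curvature gives
$$\big(s\partial_s+\tfrac12x^T\cdot\nabla\big)(s|A|^2)=s\langle A,\nabla^2\sigma\rangle+s\sigma\operatorname{tr}A^3.$$
The remaining part of $sD$ is $-\nabla\Psi\cdot\nabla$. Hence
$$s\,|D(s|A|^2)|\le C\eta. \tag{4.6}$$

By (4.5), $s|u\langle\nabla V,\nabla u\rangle|\le\eta s|\nabla u|^2+C\eta zu^2$. Also $-sN'=\Lambda\alpha\theta$. By (4.1) and $\varrho^2=sz$, we have $\eta z\le\theta(\alpha+z^2/\alpha)$. Inserting these facts and (4.4)–(4.6) into (4.3) gives
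$$\int s^2|Pu|^2d\mathfrak m\ge\int\Big(|\mathcal Su|^2+\Lambda\alpha\theta u^2-C\theta\big(\alpha u^2+s|\nabla u|^2+\alpha^{-1}z^2u^2\big)\Big)d\mathfrak m. \tag{4.7}$$

**Step 3: estimates on a time slice.** In this step all integrals are with respect to $d\gamma$ at a fixed $s$. We have
$$\operatorname{div}x^T=n-H\langle x,\nu\rangle\le C,\qquad \langle x,\nabla f\rangle\ge\frac{|x^T|^2}{4s}.$$
Moreover $\langle x,\nu\rangle^2\le2\eta^2\varrho^2+Cs$, so $z\le2|x^T|^2/s+C$. Integrating $\operatorname{div}(\psi^2e^{-f}x^T)$ and using Cauchy–Schwarz gives
$$\int z\psi^2\le C\int\big(\psi^2+s|\nabla\psi|^2\big) \tag{4.8}$$
for compactly supported $\psi$.

Since $\mathcal S=s\Delta_f+N-\frac12V+s|A|^2$, for any smooth $\zeta$ we have
$$\begin{aligned}
\int s|\nabla(\zeta u)|^2&=\int\big(s|\nabla\zeta|^2u^2-\zeta^2u\,s\Delta_fu\big)\\
&\le\int\Big(s|\nabla\zeta|^2u^2+C(\alpha+\varepsilon_0z)\zeta^2u^2+\zeta^2|u||\mathcal Su|\Big).
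\end{aligned}$$
Take $\zeta=1$ and absorb the $\varepsilon_0$ term using (4.8). This gives
$$\int s|\nabla u|^2\le C\int(\alpha u^2+|\mathcal Su|^2).$$
Now take $\zeta=\sqrt z$, for which $s|\nabla\zeta|^2\le1$, and apply (4.8) to $\zeta u$. This gives
$$\int z^2u^2\le C\int\big(\alpha zu^2+\varepsilon_0z^2u^2+z|u||\mathcal Su|\big),$$
and hence $\int z^2u^2\le C\int(\alpha^2u^2+|\mathcal Su|^2)$. Altogether,
$$\int\big(\alpha u^2+s|\nabla u|^2+\alpha^{-1}z^2u^2\big)\le C\int\big(\alpha u^2+|\mathcal Su|^2\big). \tag{4.9}$$

**Step 4: conclusion.** The function $\theta$ depends only on $s$. By (4.7) and (4.9), the right side of (4.2) minus the left side is at least
$$\int\Big((1-C_1\theta)|\mathcal Su|^2+(\Lambda-C_1)\alpha\theta u^2\Big)d\mathfrak m,$$
with $C_1$ independent of $\alpha$, $\Lambda$ and $\varepsilon_0$. Choose $\Lambda=C_1$, and then $\varepsilon_0$ small. ∎

### 4.3 Proof of the equivalences

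Clearly (e)⇒(d)⇒(b) and (e)⇒(a). Each of (a) and (b) implies (c) by Theorem A(2). For (a) we use that a nonzero eigenfunction cannot vanish on an open set. It remains to prove (c)⇒(e).

Let $u$ be the height of $M'$ over $M$. By (3.5), the comparison $|u|\asymp|h|$ and interior estimates, $[u]_2\le C_j\varrho^j$ for every $j$. Thus (2.1) gives
$$s^2|Pu|^2\le Cs\,(u^2+s|\nabla u|^2).$$
By (4.1), $\theta\ge\eta(1)s^{1/20}$ for $s\le1$. So there is $r_2<r_1/2$, independent of $\alpha$, such that
$$s^2|Pu|^2\le\tfrac12\theta\,(\alpha u^2+s|\nabla u|^2)\qquad\text{on }\{\varrho\le r_2\}. \tag{4.10}$$

Let $\kappa\in(0,r_2^2/2)$ be a constant to be chosen. Put $s_*=\kappa/\alpha$ and normalize $k(s_*)=0$. With $\xi=s_*/s$, the bounds $\alpha\le N\le2\alpha$ and $\eta\le\frac18$ give
$$e^{k}\le\max\{\xi^2,\xi^4\}^\alpha,\qquad e^{-f}\le Cs^{-n/2}e^{k}e^{-\varrho^2/(8s)} .$$

Let $\chi(\varrho)$ be a cutoff equal to $1$ for $\varrho\le r_2$ and to $0$ for $\varrho\ge2r_2$. Inequality (4.2) applies to $\chi u$. Indeed, $u$ vanishes to infinite order in $\varrho$, and $\varrho^je^{-\varrho^2/(8s)}\le C_js^{j/2}$. So for fixed $\alpha$ all the integrals converge, and an additional cutoff near $s=0$ can be removed.

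Absorb the region $\{\varrho\le r_2\}$ using (4.10). On the rest of the support, $P(\chi u)$ is bounded. With $a=r_2^2/16$, we obtain
$$\int_{\{\varrho\le r_2\}}\theta u^2\,d\mathfrak m\le C\int_0^{4r_2^2}s^{-n/2-1}e^{k-2a/s}\,ds\le C\sup_{\xi>0}\Big(\max\{\xi^2,\xi^4\}\,e^{-a\xi/\kappa}\Big)^\alpha .$$
Here $C$ is independent of $\alpha$. Fix $\kappa$ so small that the right side is at most $Ce^{-\alpha}$.

On $\{s_*/2\le s\le s_*,\ |x|^2\le\kappa\}$ we have $\varrho\le r_2$, $k\ge0$, $e^{-|x|^2/(4s)}\ge e^{-\alpha/2}$ and $\theta s^{-n/2-1}\ge c$. Therefore
$$\int_{s_*/2}^{s_*}\int_{M_{-s}\cap B_{\sqrt\kappa}}u^2\,d\mathcal H^n\,ds\le Ce^{-\alpha/2}=Ce^{-\kappa/(2s_*)} .$$
As $\alpha\ge1$ is arbitrary, this holds for every $s_*\le\kappa$. Interior estimates on cylinders of size $c\sqrt{s_*}$ give $|u|\le Ce^{-c/s}$ on $M_{-s}\cap B_{\sqrt\kappa/2}$ for small $s$. Since $|u|\asymp|h|$, this is (e). ∎

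## 5. Proof of Theorem C

### 5.1 Entire graphs

The unrescaled height satisfies $|h|\le\varepsilon\varrho$ and $|\nabla h|\le\varepsilon$ for $-1\le t<0$. For small $\varepsilon$, the flow is locally a Lipschitz graph over a hyperplane at scale $c\varrho$. The interior estimates of [EH] give
$$|\nabla^jh|\le C_j\min\{\varrho,\sqrt{1+t}\}^{1-j}\qquad(j\ge1). \tag{5.1}$$
So $w\to0$ in $C^\infty_{\rm loc}$, and the flow is modelled on $\Sigma$ by (F1).

If $\lambda>-\infty$, Theorem A(2) gives a point $x_0\in\mathcal C$ with $h(x_0,0)\ne0$. By continuity, $\sup|w(\tau)|\ge ce^{\tau/2}$ for large $\tau$.

Suppose $\lambda=-\infty$, and fix $\tau_1>0$. By (3.5) and (5.1), $\varrho^{-1}[h]_2$ is bounded for $t\ge-e^{-\tau_1}$. By (2.1), the error $E=\partial_\tau w-Lw$ satisfies $\|E\|\le Ce^{-\tau/2}\|w\|_1$ for $\tau\ge\tau_1$.

We now use the frequency argument of [AN], as in [DH1, So]. The bounds (5.1) justify the differentiations. Let $K=1+\max\operatorname{spec}L$ and $\mathcal N=\langle(K-L)w,w\rangle/\|w\|^2\ge1$. As long as $w\neq0$,
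$$\mathcal N'=\frac{-2\|(K-L-\mathcal N)w\|^2+2\langle E,(K-L-\mathcal N)w\rangle}{\|w\|^2}\le\frac{\|E\|^2}{2\|w\|^2}\le Ce^{-\tau}\mathcal N,$$
and $(\log\|w\|)'\ge-C\mathcal N$. If $w(\tau_1)\ne0$, it follows that $\|w\|\ge ce^{-C\tau}$, a contradiction. As $\tau_1$ is arbitrary, $w\equiv0$. This proves C(1).

Under the hypotheses of [So, Theorem 1.1], estimate (5.1) still holds. It makes $w$ uniformly Lipschitz on $(\Sigma\cap B_R)\times[1,\infty)$ for each $R$. Integrability of $\|w\|_{C^0}$ then gives $w\to0$ locally uniformly. Since $w$ is bounded, C(1) gives $w\equiv0$, as claimed in the introduction.

### 5.2 Closed flows

For a closed flow $M$, let $\overline M_0$ be the Hausdorff limit of $M_t$ as $t\uparrow0$. It is the compact set of points $p$ with Gaussian density $\Theta(p,0)\ge1$.

We first check the assertion about (H). Apply White's stratification theorem [Wh] at time $0$. Outside a set of dimension at most $n-2$, each singular point has a tangent flow that splits off $\mathbb R^{n-1}$. If this tangent flow is smooth, embedded and of multiplicity one, its cross-section is a line or a circle. A line would make the point regular, so (H) holds. For $n=2$, all tangent flows at the first singular time are smooth, embedded and of multiplicity one, by Ilmanen [Il] and Bamler–Kleiner [BK].

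*Proof of C(2).* Suppose $\lambda(\mathbf\Sigma,M')=-\infty$. Let $Z$ be the set of $p\in\mathcal C$ such that $(p,0)$ is a regular point of $M'$ and $\overline{M'_0}=\mathcal C$ near $p$. This set is open in $\mathcal C$ and bounded. By Theorem B it contains $\mathcal C\cap B_r$ for some $r>0$.

Let $p\in\mathcal C$ be a boundary point of $Z$. Then $p\in\overline{M'_0}$. If $p$ were regular, analyticity of $M_0'$ and $\mathcal C$ would give $p\in Z$. So $p$ is singular.

If one tangent flow at $(p,0)$ is a multiplicity-one cylinder, then all are, by [CIM]. By upper semicontinuity of Gaussian density, every blow-up of $\overline{M'_0}$ at $p$ then lies in the axis of a cylinder. The axis has dimension at most $n-1$, so $Z$ has $n$-dimensional density zero at $p$.

By (H), the measure-theoretic boundary of $Z$ in $\mathcal C$ is therefore $\mathcal H^{n-1}$-null. By Federer's criterion and the Gauss–Green theorem [Fe, 4.5.11 and 4.5.6], such a set has zero perimeter. Thus $Z$ is null or conull in each component of $\mathcal C$. This is impossible, because $Z$ is nonempty, open and bounded, and each component has infinite measure.

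Hence $\lambda>-\infty$. The last assertion follows from Theorem A(3) and A(4). ∎

*Proof of C(3).* By (F1), each flow is modelled on an AC shrinker, and has finite length, at every point of its final slice. At regular points the shrinker is a hyperplane. Both final slices are connected, being Hausdorff limits of connected compact sets.

Let $Z$ be the set of points of $\overline M_0\cap\overline{M'_0}$ near which the two sets agree. It is open in both, and it contains $0$ by Theorem B. We show that it is closed.

Let $p$ be a limit point of $Z$. In a small punctured ball about $p$, both slices are properly embedded analytic hypersurfaces. Their components correspond to the ends of the respective tangent shrinkers. Since $Z$ meets this punctured ball, some component of one slice shares an open set with a component of the other. By analyticity these components are equal.

By (F4), analyticity and connectedness, the two tangent shrinkers at $p$ are equal. Condition (b) of Theorem B holds at $p$ along the common component. Hence (d) holds, and $p\in Z$.

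It follows that $\overline M_0=Z=\overline{M'_0}$. Now apply (F5). ∎

## 6. Proof of Theorem D

We construct nonlinear analogues of Jones's caloric functions supported in a time strip [Jo]. The rescaled graph equation is autonomous:
$$\partial_\tau w=Lw+\mathcal Q(w), \tag{6.1}$$
where $\mathcal Q$ is a smooth function of $(y,w,\nabla w,\nabla^2w)$ that vanishes to second order at the zero jet.

**Lemma 4.** *Given $R$, $j$ and $\epsilon>0$, there is a smooth solution of (6.1) on $(\Sigma\cap B_R)\times[0,1]$ that vanishes near $\tau=0$ and $\tau=1$, is positive at $\tau=\frac12$, and has $C^j$ norm at most $\epsilon$.*

*Proof.* Doubling a large connected compact domain of $\Sigma$ gives a closed connected manifold $X$ containing $K=\Sigma\cap\overline B_{2R}$. Extend the metric, the weight and the potential of $L$ from $K$ to $X$, and cut off $\mathcal Q$ outside $K$. Fix balls $\mathcal O'\Subset\mathcal O\Subset X\setminus K$. We solve (6.1) on $X$ with an added source supported in $\mathcal O$. Write $|\cdot|_*$ for the spatial or parabolic $C^{2,1/2}$ norm.

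*Linear control.* Statement (F6) holds for $L$ on $X$. Indeed, conjugation by the positive first eigenfunction turns $L$ into $b^{-1}\operatorname{div}(b\nabla\cdot)$ plus a constant, for some $b>0$. This is the Laplacian of the warped product $X\times_bS^1$ acting on $S^1$-invariant functions, and controls can be averaged over $S^1$.

Given $w_0$ and $T\le1$, let $z_1$ be the linear solution steered from $w_0$ to $0$ by a control in $\mathcal O'$. Let $z_0$ be the uncontrolled solution. Choose a cutoff $\vartheta=\vartheta(\tau/T)$ equal to $1$ near $\tau=0$ and to $0$ near $\tau=T$. Choose $\chi\in C_c^\infty(\mathcal O)$ equal to $1$ near $\overline{\mathcal O'}$. Set
$$z=\vartheta z_0+(1-\chi)(z_1-\vartheta z_0).$$
Then $z(0)=w_0$, $z(T)=0$, and $(\partial_\tau-L)z$ is supported in $\mathcal O$.

Extend $z_1-\vartheta z_0$ by zero to negative times. Away from $\overline{\mathcal O'}$ it solves the linear equation with source $-(\partial_\tau\vartheta)z_0$. Interior Schauder estimates therefore give $|z|_*\le e^{C/T}|w_0|_*$.

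*Nonlinear control.* If $|z|_*$ is small, the contraction principle solves
$$(\partial_\tau-L)\zeta=\mathcal Q(z+\zeta),\qquad\zeta(0)=0,$$
with $|\zeta|_*\le C|z|_*^2$, uniformly in $T\le1$. Then $w=z+\zeta$ solves (6.1) outside $\mathcal O$, and
$$|w|_*\le e^{C/T}|w_0|_*,\qquad |w(T)|_*\le e^{C/T}|w_0|_*^2 .$$

Repeat this on consecutive intervals of lengths $T_i=\frac1{12}(\frac23)^i$, $i\ge0$, whose sum is $\frac14$. The norms $\epsilon_i$ of the successive initial values satisfy $\epsilon_{i+1}\le e^{C(3/2)^i}\epsilon_i^2$. Since $\sum(3/4)^i<\infty$, the norm of $w$ on the $i$-th interval is at most $(C\epsilon_0)^{2^i}$. So for small $\epsilon_0$ the iteration continues indefinitely. It steers $w_0$ to $0$ in time $\frac14$, with $|w|_*\le C\epsilon_0$ on $K$.

*The solution.* Take $w=0$ on $[0,\frac14]$. On $[\frac14,\frac12]$ use the source $\epsilon'F$, where $0\le F\in C_c^\infty(\mathcal O)$ is nonzero. By the strong maximum principle, the linear solution with source $F$ is positive on $X$ at time $\frac12$. The nonlinear correction is $O(\epsilon'^2)$, so $w(\frac12)>0$ for small $\epsilon'$. Steer $w$ to zero on $[\frac12,\frac34]$, and extend it by zero.

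On $K$ the result solves (6.1), with $|w|_*\le C\epsilon'$. Interior regularity makes it smooth on $\Sigma\cap B_R$, with $C^j$ norm at most $C_j\epsilon'$. ∎

For each large integer $j$, place on $[j,j+1]$ the solution of Lemma 4 with $R=e^{j+1}$ and $\epsilon=e^{-j^2}$. These solutions join smoothly. The unrescaled height $U'$ is defined on $\Sigma_t\cap B_1$ for small $|t|$, and each of its derivatives is $O(|t|^m)$ for every $m$.

Its graph is therefore an embedded flow modelled on $\Sigma$, with $\lambda=-\infty$. At the times $t=-e^{-j-1/2}$ we have $U'>0$ everywhere. This proves Theorem D. ∎

## References

* [AN] S. Agmon, L. Nirenberg, *Lower bounds and uniqueness theorems for solutions of differential equations in a Hilbert space*, Comm. Pure Appl. Math. 20 (1967).
* [BK] R. Bamler, B. Kleiner, *On the multiplicity one conjecture for mean curvature flows of surfaces*, arXiv:2312.02106.
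* [Be] J. Bernstein, *Asymptotic structure of almost eigenfunctions of drift Laplacians on conical ends*, Amer. J. Math. 142 (2020); arXiv:1708.07085.
* [CLSZ] J. Chen, T.-K. Lee, A. Sun, X. Zhao, *Closed mean curvature flows with prescribed tangent flows*, arXiv:2607.23879.
* [CS] O. Chodosh, F. Schulze, *Uniqueness of asymptotically conical tangent flows*, Duke Math. J. 170 (2021); arXiv:1901.06369.
* [CIM] T. Colding, T. Ilmanen, W. Minicozzi, *Rigidity of generic singularities of mean curvature flow*, Publ. Math. IHÉS 121 (2015).
* [DH1] J. Daniels-Holgate, O. Hershkovits, *How close is too close for singular mean curvature flows?*, preprint (2025).
* [DH2] J. Daniels-Holgate, O. Hershkovits, *Backwards uniqueness for mean curvature flow with asymptotically conical singularities*, arXiv:2507.16805.
* [EH] K. Ecker, G. Huisken, *Interior estimates for hypersurfaces moving by mean curvature*, Invent. Math. 105 (1991).
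* [EF] L. Escauriaza, F. J. Fernández, *Unique continuation for parabolic operators*, Ark. Mat. 41 (2003).
* [EFV] L. Escauriaza, F. J. Fernández, S. Vessella, *Doubling properties of caloric functions*, Appl. Anal. 85 (2006).
* [Fe] H. Federer, *Geometric Measure Theory*, Springer, 1969.
* [FI] A. Fursikov, O. Imanuvilov, *Controllability of Evolution Equations*, Seoul National University, 1996.
* [HZ] Y. Huang, X. Zhao, *On the rate of convergence of cylindrical singularity in mean curvature flow*, preprint (2025).
* [Il] T. Ilmanen, *Singularities of mean curvature flow of surfaces*, preprint (1995).
* [Jo] B. F. Jones, *A fundamental solution for the heat equation which is supported in a strip*, J. Math. Anal. Appl. 60 (1977).
* [KT] H. Koch, D. Tataru, *Carleman estimates and unique continuation for second order parabolic equations with nonsmooth coefficients*, Comm. PDE 34 (2009).
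* [LL] C. Laurent, M. Léautaud, *Observability of the heat equation, geometric constants in control theory, and a conjecture of Luc Miller*, arXiv:1806.00969.
* [LR] G. Lebeau, L. Robbiano, *Contrôle exact de l'équation de la chaleur*, Comm. PDE 20 (1995).
* [MS] R. Martin-Hagemayer, N. Sesum, preprint (2025), as cited in [So].
* [MZ] F. Merle, H. Zaag, *Optimal estimates for blowup rate and behavior for nonlinear heat equations*, Comm. Pure Appl. Math. 51 (1998).
* [Mi] L. Miller, *A direct Lebeau–Robbiano strategy for the observability of heat-like semigroups*, Discrete Contin. Dyn. Syst. B 14 (2010).
* [So] Q. Song, *Convergence rate of rescaled mean curvature flows over asymptotically conical shrinkers*, arXiv:2611.31476.
* [Wa] L. Wang, *Uniqueness of self-similar shrinkers with asymptotically conical ends*, J. Amer. Math. Soc. 27 (2014).
* [Wh] B. White, *Stratification of minimal surfaces, mean curvature flows, and harmonic maps*, J. Reine Angew. Math. 488 (1997).
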